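\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Vol}{\mathfrak{V}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}

\title{Sparse linear inequalities are solvable in primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be an $m$-by-$d$ matrix with real algebraic entries in general position, where $d\geq m+2$. The expected number of solutions $n\in[N]^d$ to $\Vert Ln+v\Vert_\infty\leq\eps$ has order $M=\eps^mN^{d-m}$. Walker used Gowers norms to count the prime solutions when $\eps$ is fixed. We prove the asymptotic formula whenever $M\geq N^{3/2+\delta}$, and a lower bound of the right order in a range extending below $N^{3/2}$. For the M\"obius function we obtain cancellation whenever $M\geq N^{1+\delta}$. For such a linear form in three primes this gives the approximation exponent $0.622$. The known exponents were $2/9$, and $1/4$ under the Generalised Riemann Hypothesis.

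The main new tool is a Generalised von Neumann Theorem for sparse systems, in which a Dirichlet convolution is controlled by a Gowers norm of one of its factors.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $L$ be a real $m$-by-$d$ matrix and let $v\in\R^m$. This paper concerns the solutions of
\begin{equation}\label{ineq}
\Vert Ln+v\Vert_\infty\leq\eps
\end{equation}
in which every coordinate of $n$ is a prime of size at most $N$, when $\eps$ is a negative power of $N$. A natural measure of the difficulty of the problem is
\[
M:=\eps^mN^{d-m},
\]
the order of the expected number of integer solutions. Binary problems, such as the twin prime problem, have about $N$ integer solutions. The systems treated by Green--Tao \cite{GT} and by Walker \cite{W1,W2} have at least about $N^2$. We will count primes in systems with only $N^{3/2+\delta}$ solutions, for all $m$ and $d$, and will find primes in systems that are sparser still.

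The general statements need some preparation, so we begin with the smallest case.

\begin{Corollary}[Three primes]\label{three}
Let $\lambda_1,\lambda_2,\lambda_3$ be non-zero real algebraic numbers, not all of the same sign, with $\lambda_i/\lambda_j$ irrational for all $i\neq j$. Then for every real $v$ there are infinitely many triples of primes with
\[
|\lambda_1p_1+\lambda_2p_2+\lambda_3p_3+v|<(\max_j p_j)^{-0.622}.
\]
\end{Corollary}

\subsection{Classical results}
The inequality in Corollary \ref{three} was studied by A.~Baker \cite{B}, with a negative power of $\log\max p_j$ on the right. Vaughan \cite{V} obtained the first power saving, with any exponent less than $1/10$. R.~C.~Baker and Harman \cite{BH} reached $1/6$, and $1/4$ under the Generalised Riemann Hypothesis. Harman \cite{H} reached $1/5$, and Matom\"aki \cite{Ma} reached $2/9$. These theorems allow arbitrary real coefficients with one irrational ratio, so their hypothesis is weaker than ours. We know of no better published exponent for algebraic coefficients.

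All of these works use the Davenport--Heilbronn method, as does Parsell's count of solutions for fixed $\eps$ \cite{P}. If absolute values are placed inside the integral in that method, then even square-root cancellation in each exponential sum leaves an error of size $N^{d/2}$. One therefore needs $M>N^{d/2}$. For three primes this limits the exponent to $1/2$, and for systems it requires $d\geq 2m+1$.

Green and Tao \cite{GT}, with Ziegler \cite{GTZ}, treated systems of rational equations with $d\geq m+2$. Walker \cite{W1} showed that Gowers norms also control real inequalities weighted by bounded functions, and deduced cancellation for the M\"obius function. In \cite{W2} he obtained the asymptotic formula for primes when $L$ is algebraic and non-degenerate. In both papers $\eps$ is fixed.

\subsection{Notation}
We write $[X]$ for the set of natural numbers up to $X$, $|x|$ for the supremum norm of a vector, and $\Vert x\Vert$ for the distance from a real number to $\Z$. The letter $p$ denotes a prime and $\tau$ is the divisor function. We put $\widehat\Phi(\zeta)=\int\Phi(x)e^{-2\pi i\zeta\cdot x}\,dx$. Gowers norms are recalled in Appendix \ref{appG}.

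Arithmetic functions are real-valued, vanish outside $[N]$, and may depend on $N$. We write $f*g$ for the Dirichlet convolution restricted to $[N]$, $\delta_a$ for the indicator function of $\{a\}$, and $f_{\leq Y}$, $f_{>Y}$ for the evident restrictions of $f$.

A function is \emph{tame} if $|f(n)|\ll(\tau(n)\log N)^{O(1)}$. Products and convolutions of tame functions are tame, and a tame function satisfies $\sum_{n\leq X}|f(n)|\ll X\log^{O(1)}N$. A quantity is \emph{negligible} if it is $O_D(\log^{-D}N)$ for every $D$.

Throughout, $N$ is large. Implied constants and rates of decay may depend on $L$ and on other fixed parameters, but never on $\eps$ or $v$. The constants in the conclusion of a lemma depend only on those in its hypotheses, so each lemma applies uniformly to families of functions.

\subsection{The main corollary}
Let $S$ be the set of $n\in[N]^d$ that satisfy \eqref{ineq}, and let $\Vol$ be the volume of the set of real solutions in $[1,N]^d$. If $L$ has rank $m$ then $\Vol\ll M$. If moreover $v$ is fixed and $\ker L$ contains a vector with positive coordinates, then $\Vol\asymp M$.

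We say that $L$ is in \emph{general position} if, for each $j$, the $m$-by-$m$ minors of $L$ that avoid column $j$ are linearly independent over $\Q$. Put
\[
\theta_d:=\frac{1}{1+e^{-1/(d-1)}}>\frac12,\qquad\text{so that}\qquad\theta_3=0.6224\ldots,\quad\theta_4=0.5825\ldots.
\]

\begin{Corollary}[Algebraic coefficients]\label{alg}
Let $d\geq m+2$, let $L$ be a real algebraic $m$-by-$d$ matrix in general position, and fix $\delta>0$. Let $0<\eps\leq1$ and $v\in\R^m$.
\begin{enumerate}[(1)]
\item If $M\geq N^{3/2+\delta}$ then, for every $D$,
\[
\sum_{n\in S}\Lambda(n_1)\cdots\Lambda(n_d)=\Vol+O_D(M\log^{-D}N).
\]
\item If $M\geq N^{2-\theta_d+\delta}$ and $\Vol\gg M$, then $S$ contains $\gg M\log^{-d}N$ points with prime coordinates.
\item If $M\geq N^{1+\delta}$ then, uniformly in $f_2,\dots,f_d:[N]\to[-1,1]$,
\[
\sum_{n\in S}\mu(n_1)f_2(n_2)\cdots f_d(n_d)=o(M).
\]
\item If $M\geq N^{1+\delta}$ and $\Vol\gg M$, then $S$ contains $\gg M\log^{-d}N$ points in which $n_1$ is prime and each other coordinate is a product of exactly two primes.
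\end{enumerate}
\end{Corollary}

The exponent $1$ in part (3) is the natural limit. Once different solutions have different values of $n_d$, the function $f_d$ can be chosen to cancel the sign of $\mu(n_1)$. We do not reach this limit for the primes. The constants are ineffective.

\subsection{Examples}
Suppose that $L$ is as in Corollary \ref{alg} and that $\ker L$ contains a positive vector. By part (2), for every $v$ there are infinitely many $n$ with prime coordinates such that $|Ln+v|<|n|^{-\varrho}$, provided that
\begin{equation}\label{exponent}
\varrho<\frac{d-m-2+\theta_d}{m}.
\end{equation}
For comparison, the exponent in Dirichlet's theorem for integer vectors is $(d-m)/m$. Corollary \ref{three} is the case $m=1$, $d=3$.

\begin{Example}[One form in many primes]
Let $d\geq3$ and let $\lambda_1,\dots,\lambda_d$ be real algebraic numbers, linearly independent over $\Q$ and not all of the same sign. Then
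\[
|\lambda_1p_1+\dots+\lambda_dp_d+v|<(\max_jp_j)^{-(d-5/2)}
\]
has infinitely many solutions. When $v=0$, the Subspace Theorem shows that no exponent greater than $d-1$ is possible, even for integers.
\end{Example}

\begin{Example}[Irrational progressions]
Let $1,\vartheta_1,\dots,\vartheta_s$ be real algebraic numbers that are linearly independent over $\Q$. The pattern $(x,x+h,x+\vartheta_1h,\dots,x+\vartheta_sh)$ from \cite{W1} is the kernel of an $s$-by-$(s+2)$ matrix. Up to sign and scale, the minors avoiding a given column are the differences between one of $0,1,\vartheta_1,\dots,\vartheta_s$ and the others. Hence the matrix is in general position. Only $O(N)$ solutions have $h=0$, so there are infinitely many pairs of primes $p\neq q$ for which every $p+\vartheta_i(q-p)$ lies within $\max(p,q)^{-1/(2s)}$ of a prime.
\end{Example}

\section{The main theorem}

We will work with the following multilinear form.

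\begin{Definition}[Solution count]
For arithmetic functions $f_1,\dots,f_d$ put
\[
T(f_1,\dots,f_d):=\frac1M\sum_{n\in S}f_1(n_1)\cdots f_d(n_d).
\]
Let $\Vert f\Vert_T$ be the supremum of $|T(f_1,\dots,f_d)|$ over all tuples in which one entry is $f$ and the others are bounded by $1$. We write $f\approx g$ if $\Vert f-g\Vert_T$ is negligible.
\end{Definition}

\subsection{Non-degeneracy and irrationality}
Let $V\subset\R^d$ be the row space of $L$. Following \cite{GT,W1}, we call $L$ \emph{non-degenerate} if it has rank $m$ and every non-zero vector of $V$ has at least three non-zero coordinates. Equivalently, any $d-2$ columns of $L$ span $\R^m$. A matrix in general position with $d\geq m+2$ is non-degenerate.

Algebraicity is used only to verify the next condition.

\begin{Definition}[Irrationality]\label{irr}
We say that $L$ is \emph{$(\theta,\eta)$-irrational at scale $(N,\eps)$} if there do not exist $w\in V$ and indices $i\neq j$ such that
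\[
\tfrac12\leq|w|\leq N^\eta/\eps,\qquad\Vert w_i\Vert\leq N^{\eta-\theta},\qquad\Vert w_l\Vert\leq N^{\eta-1}\quad\text{for all }l\neq i,j.
\]
\end{Definition}

A volume calculation predicts about $N^{2-\theta+O(\eta)}/M$ essentially different such $w$. So one expects the condition to hold when $M$ is a little larger than $N^{2-\theta}$. Lemma \ref{subspace} confirms this for algebraic matrices in general position.

The condition also covers many transcendental matrices. Suppose that $\max_{l\neq j}\Vert w_l\Vert\gg|w|^{-C}$ for all $j$ and all $w\in V$ with $|w|\geq1/2$. Then it holds, for small $\eta$, whenever $\eps\geq N^{-\varrho}$ with $\varrho<\theta/C$. It does exclude systems that contain an exact rational equation.

\subsection{Statement of the theorem}

\begin{Theorem}[Main Theorem]\label{main}
Fix a non-degenerate real $m$-by-$d$ matrix $L$, and fix $1/2\leq\theta\leq1$ and $0<\eta\leq1/10$. Let $N^{-d}\leq\eps\leq1$ and $v\in\R^m$, and suppose that $L$ is $(\theta,\eta)$-irrational at scale $(N,\eps)$.
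\begin{enumerate}[(1)]
\item If $\theta=1/2$ then $T(\Lambda,\dots,\Lambda)-\Vol/M$ is negligible.
\item If $\theta<\theta_d$, and $\kappa:=\log\frac{\theta}{1-\theta}$, then the number of points of $S$ with prime coordinates is at least
\[
\Big((1+\kappa)^{d-1}\big(1-(d-1)\kappa\big)\Vol-o(M)\Big)\log^{-d}N.
\]
\item We have $\Vert\mu\Vert_T=o(1)$.
\item At least $(2^{-d}\Vol-o(M))\log^{-d}N$ points of $S$ have $n_1$ prime and each other coordinate a product of exactly two primes.
\end{enumerate}
\end{Theorem}

The condition $\theta<\theta_d$ says exactly that $(d-1)\kappa<1$. Thus Corollary \ref{alg} follows from Theorem \ref{main} and Lemma \ref{subspace}.

\subsection{The proof strategy}
The argument of \cite{W1} replaces each integer by a short real interval, at the cost of a power of $\eps$. Some loss of this kind is unavoidable. Consider $|\lambda_1n_1+\lambda_2n_2+n_3|\leq\eps$, and let $g$ take random signs on arcs of $\R/\Z$ of length $10\eps$. Then $g(\lambda_1n_1)g(-\lambda_2n_2)=1$ on most solutions, although both factors have small Gowers norms. So we must use more about the primes than their Gowers uniformity.

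Cauchy--Schwarz does bound $T(f_1,\dots,f_d)$ by a box norm of $f_1$. The directions of this norm are Bohr sets, of density about $M/N^2$ when $M<N^2$. Now suppose that $f_1=\alpha*\beta$, and write $n_1=ab$. For each fixed $a$ we obtain a box norm of $\beta$, along the sets $\{h:ah\in\mathcal B\}$, where $\mathcal B$ runs over these Bohr sets. These sets are just as sparse, but they vary with $a$.

In Section \ref{secSpec} we show that no frequency away from $0$ lies in the spectrum of many of them. This allows the average of box norms to be \emph{concatenated} into a single Gowers norm of $\beta$, which is done in Section \ref{secGvN}. The sets need only contain a small power of $N$ elements, so $a$ may be almost as large as $M/N$. Vaughan's identity requires $a$ up to $N^{1/2}$, and this explains the threshold $N^{3/2}$.

Section \ref{secDiv} treats the convolutions in which $\beta$ is not uniform. In Gowers norms, the constant function is close to a normalised count of the prime factors in a dyadic range. We may therefore insert a small prime factor into one variable and transfer it to another. Repeating this reduces every convolution that we need to a short divisor sum. Section \ref{secProof} combines these results with Vaughan's identity and with a sieve.

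Several ideas here come from earlier work. Concatenation is due to Tao and Ziegler \cite{TZ} and was made quantitative by Peluse and Prendiville \cite{PP}. Our Appendix \ref{appG} follows the approach of Kravitz, Kuca and Leng \cite{KKL}. Green and Sawhney \cite{GS} used concatenation, with general probability measures, to bound Type II sums by Gowers norms. Grimmelt and Ter\"av\"ainen \cite{GrT} used it for linear patterns averaged over large coefficients. The insertion of a small prime is modelled on the Tur\'an--Kubilius inequality and Ramar\'e's identity. The Gowers norms of the divisor function were studied by Matthiesen \cite{Mt}, using nilsequences. Our sieve inequality is a form of the vector sieve \cite{BF,Ma}. Finally, we rely on Leng's bound for the Gowers norms of $\mu$ (Theorem \ref{leng}).

From now until the end of Section \ref{secProof} we assume the hypotheses of Theorem \ref{main}, and we put
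\[
z:=N^{1-\theta+\eta/4},\qquad R_0:=N^{\eta/(4d)}.
\]

\section{Lattice points}

For $I\subset[d]$ let $L_I$ be the matrix formed by the columns indexed by $I$. Define a norm on $\R^I$ by
\[
\Vert\zeta\Vert_I:=\min_{w\in V}\max\Big(\eps|w|,\ N\max_{l\in I}|\zeta_l-w_l|\Big).
\]
Note that $|\zeta|\leq2N^d\Vert\zeta\Vert_I$. Definition \ref{irr} gives
\begin{equation}\label{nodual}
\Vert k\Vert_I>N^\eta\qquad\text{whenever }|I|=d-1\text{ and }k\in\Z^I\setminus\{0\}.
\end{equation}

\begin{Lemma}[Fourier decay]\label{decay}
Let $|I|=d-1$ and $N^{-\eta/8}\leq\sigma\leq1$. Let $F$ and $G$ be smooth compactly supported functions on $\R^I$ and $\R^m$ whose derivatives of each order $k\geq0$ are $O_k(\sigma^{-k})$. Put $\Phi(x)=F(x/N)G(L_Ix/\eps)$, and let $W$ be the volume of its support. Then
\[
|\widehat\Phi(\zeta)|\ll_kW(1+\sigma\Vert\zeta\Vert_I)^{-k}.
\]
Moreover, if $\Gamma$ is a translate of $\prod_{l\in I}r_l^{-1}\Z$ with $r_l\in[N]$, then the sum of $|\widehat\Phi(\zeta)|$ over those $\zeta\in\Gamma$ with $\Vert\zeta\Vert_I>N^{\eta/4}$ is $O(W/N)$.
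\end{Lemma}

\begin{proof}
Choose $J\subset I$ with $L_J$ invertible, and use $u=((x_l/N)_{l\in I\setminus J},L_Ix/\eps)$ as coordinates. Both $x/N$ and $L_Ix/\eps$ are linear functions of $u$ with bounded coefficients. Hence the derivatives of $\Phi$ of order $k$ in $u$ are $O_k(\sigma^{-k})$. Let $w=L^Ty$ be the vector of $V$ that agrees with $\zeta$ on $J$. Then $\zeta\cdot x=\zeta'\cdot u$, where
\[
\zeta'=\big((N(\zeta_l-w_l))_{l\in I\setminus J},\ \eps y\big),\qquad|\zeta'|\gg\Vert\zeta\Vert_I.
\]
Integration by parts gives the first claim.

For $X\geq1$, the set $\Gamma$ has $(NX)^{O(1)}$ points with $\Vert\zeta\Vert_I\leq X$. In the range of summation $\sigma\Vert\zeta\Vert_I\geq\Vert\zeta\Vert_I^{1/2}$. The second claim follows on taking $k$ large.
\end{proof}

\begin{Lemma}[Counting in a fibre]\label{count}
Let $|I|=d-1$. Let $Q\subset\R^I$ and $Q'\subset\R^m$ be axis-parallel boxes of diameters $O(N)$ and $O(\eps)$. Let $r_l$, for $l\in I$, be natural numbers with product $r\leq N^{\eta/4}$. Then the number of $n\in Q\cap\prod_lr_l\Z$ with $L_In\in Q'$ is
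\[
\frac1r\Big(\vol\{x\in Q:L_Ix\in Q'\}+O(N^{-\eta/8}M/N)\Big).
\]
The volume here is $O(M/N)$.
\end{Lemma}

\begin{proof}
Choose $J$ as before. Fixing the coordinates outside $J$ confines the others to a set of volume $O(\eps^m)$, which gives the last claim.

Put $\sigma=N^{-\eta/8}$. Take smooth minorants and majorants of $1_Q$ and $1_{Q'}$, with values in $[0,1]$, that differ from them only within $\sigma N$ and $\sigma\eps$ of the respective boundaries. This produces a minorant and a majorant $\Phi$ of the kind in Lemma \ref{decay}, with $W\ll M/N$. Each $\widehat\Phi(0)$ differs from the stated volume by $O(\sigma M/N)$, by the same volume argument. Here, for a face of $Q$ on which $x_l$ is constant, we use non-degeneracy to choose $J$ with $l\notin J$.

By Poisson summation, the sum of $\Phi$ over $\prod r_l\Z$ is $r^{-1}\sum_\zeta\widehat\Phi(\zeta)$, where $\zeta$ runs over $\prod r_l^{-1}\Z$. If $\zeta\neq0$ then \eqref{nodual}, applied to $r\zeta$, gives $\Vert\zeta\Vert_I>N^{3\eta/4}$. Lemma \ref{decay} finishes the proof.
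\end{proof}

Let $S^+=\{n\in\Z^d:|n|\leq2N,\ |Ln+v|\leq2\eps\}$. By Lemma \ref{count},
\begin{equation}\label{fibre}
\#\{n\in S^+:n_i=x\}\ll M/N\qquad\text{for all }i\text{ and }x.
\end{equation}
With H\"older's inequality this gives
\begin{equation}\label{crude}
\Vert f\Vert_T\ll\frac1N\sum_n|f(n)|,\qquad|T(f_1,\dots,f_d)|\ll\prod_{j=1}^d\Big(\frac1N\sum_n|f_j(n)|^d\Big)^{1/d}.
\end{equation}

We also need the following observation. Let $Q\subset[1,N]^{d-1}$ be a box, and let $V_Q(x_1)$ be the volume of the set of $(x_2,\dots,x_d)\in Q$ with $|Lx+v|\leq\eps$. These sets are parallel sections of a convex set, so $V_Q$ is unimodal by the Brunn--Minkowski inequality. Therefore
\begin{equation}\label{section}
V_Q\text{ has maximum and total variation }O(M/N).
\end{equation}
Summing Lemma \ref{count} over $n_1$, and comparing the sum with an integral, we obtain
\begin{equation}\label{ones}
T(1,\dots,1)=\Vol/M+O(N^{-\eta/8}).
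\end{equation}

\section{Dilating the spectrum}\label{secSpec}

The first lemma says that, under a mild separation hypothesis, few dilates of a generalised progression in $\R/\Z$ pass close to any given point.

\begin{Lemma}[Few dilates meet a point]\label{dilates}
Fix $n\geq1$, $C\geq1$ and $0<\gamma\leq1$. There is a constant $c>0$ with the following property. Let $\Vert\cdot\Vert_*$ be a norm on $\R^n$ with $|x|\leq N^C\Vert x\Vert_*$, let $\ell$ be a real linear form on $\R^n$, and let $\delta>0$. Suppose that
\[
\Vert\ell(k)\Vert>N^\gamma\delta\qquad\text{for all }k\in\Z^n\text{ with }0<\Vert k\Vert_*\leq N^\gamma.
\]
Then, for every $\xi\in\R$, every interval of length $N^c$ contains at most $N^{o(1)}$ integers $a$ for which
\[
\Vert a\ell(k)-\xi\Vert\leq\delta\qquad\text{for some }k\in\Z^n\text{ with }0<\Vert k\Vert_*\leq1.
\]
The bound $N^{o(1)}$ depends only on $n$, $C$ and $\gamma$.
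\end{Lemma}

\begin{proof}
Choose an integer $q\geq n$ with $(C+1)n/(q+1-n)\leq\gamma/2$. Put $R=3q+1$, $c=\gamma/(8R^2)$ and $H=N^c$. Write the integers in question as $a_0+b$, with $b$ in a set $E$ of integers in $[0,H]$, and choose a suitable vector $k(b)$ for each. At the cost of a factor $n$ in $|E|$, we may assume that one fixed coordinate $x(b)$ of $k(b)$ is non-zero for all $b\in E$. We may also assume that $|E|\geq R$. We will show that $x(b)$ is essentially a rational function of $b$.

\emph{Step 1.} Suppose that the integers $c_b$ satisfy $\sum|c_b|\leq N^\gamma/H$. We claim that
\begin{equation}\label{step}
\sum c_b=0\quad\text{and}\quad\sum c_bk(b)=0\qquad\text{imply}\qquad\sum c_b\,b\,k(b)=0.
\end{equation}
Indeed, the vector $k^*=\sum c_bbk(b)$ has $\Vert k^*\Vert_*\leq N^\gamma$, and
\[
\ell(k^*)=\sum c_b\big((a_0+b)\ell(k(b))-\xi\big).
\]
Hence $\Vert\ell(k^*)\Vert\leq N^\gamma\delta$, which forces $k^*=0$.

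\emph{Step 2.} Let $E'\subset E$ have $R$ elements. We claim that there are non-zero polynomials $Q,W\in\Z[X]$, with coefficients of size $N^{O(1)}$, such that
\begin{equation}\label{rational}
\deg W<\deg Q\leq q,\qquad Q(b)x(b)=W(b)\quad\text{for all }b\in E'.
\end{equation}
Let $\Delta$ be the Vandermonde determinant of $E'$, and put $u_b=\Delta/\prod_{b'\in E'\setminus\{b\}}(b-b')$. These are integers of size at most $H^{R^2/2}$. By Lagrange interpolation,
\begin{equation}\label{lagrange}
\sum_{b\in E'}u_bF(b)=\Delta\cdot(\text{coefficient of }X^{R-1}\text{ in }F)\qquad\text{if }\deg F\leq R-1.
\end{equation}
The condition $\sum u_bQ(b)k(b)=0$ is a system of $n$ linear equations in the $q+1$ coefficients of $Q$. Its entries are integers of size at most $N^{C+1}/(q+1)$. By Siegel's lemma it has a non-zero integer solution $Q$ with coefficients at most $N^{\gamma/2}$.

For $0\leq i\leq R$ the integers $c_b=u_bQ(b)b^i$ are small enough for Step 1. By \eqref{lagrange} they sum to zero when $i\leq R-2-\deg Q$. Applying \eqref{step} for $i=0,1,\dots$ in turn, we find that
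\[
\sum_{b\in E'}u_bb^iQ(b)x(b)=0\qquad\text{for }0\leq i\leq R-1-\deg Q.
\]
Let $W$ be the polynomial of degree at most $R-1$ that interpolates $Q(b)x(b)$ on $E'$. It is non-zero because $R>q$. If $\deg W\geq\deg Q$, then the choice $i=R-1-\deg W$ contradicts \eqref{lagrange}. Multiplying $Q$ and $W$ by $\Delta$ gives \eqref{rational}.

\emph{Step 3.} Fix one such $E'$, $Q$ and $W$. We claim that $Q(b)x(b)=W(b)$ for all but at most $q$ elements of $E$. Otherwise, apply Step 2 to a set consisting of $q+1$ exceptions and $2q$ elements of $E'$, obtaining $Q'$ and $W'$. The polynomial $QW'-Q'W$ has degree less than $2q$ and has $2q$ roots, so it vanishes. At least one of the exceptions has $Q'(b)\neq0$. There $Q'(b)Q(b)x(b)=Q(b)W'(b)=Q'(b)W(b)$, a contradiction.

Finally, write $W/Q=W_0/Q_0$, where $W_0$ and $Q_0$ are coprime factors of $W$ and $Q$ in $\Z[X]$. Their coefficients have size $N^{O(1)}$, and $\deg Q_0\geq1$. For all but $2q$ elements $b\in E$ we have $Q_0(b)\mid W_0(b)$. Then $Q_0(b)$ divides the resultant of $Q_0$ and $W_0$, which is a non-zero integer of size $N^{O(1)}$. Since $Q_0$ takes each value at most $q$ times, the divisor bound gives $|E|\leq N^{o(1)}$.
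\end{proof}

We now construct the shifts along which Cauchy--Schwarz will be applied. Fix a smooth function $\psi$, supported on $[-1,1]$, with $\psi\geq0$, $\widehat\psi\geq0$ and $\psi(0)=1$. Extend it to vectors by taking the product over the coordinates. Let $2\leq j\leq d$ and $N^{-\eta/8}\leq\sigma\leq1$. Put $I=[d]\setminus\{j\}$ and
\[
\Phi(x)=\psi\Big(\frac{x}{\sigma N}\Big)\psi\Big(\frac{L_Ix}{\sigma\eps}\Big)\qquad(x\in\R^I).
\]
For a natural number $a$, let $h^{(a,j)}$ be a random element of $\{h\in\Z^d:h_j=0,\ a\mid h_1\}$, chosen with probability proportional to $\Phi$. Thus
\begin{equation}\label{shifts}
|h^{(a,j)}|\leq\sigma N,\qquad|Lh^{(a,j)}|\leq\sigma\eps.
\end{equation}
Let $\nu_{a,j}$ be the distribution of the integer $h^{(a,j)}_1/a$.

\begin{Proposition}[Averaged spectrum]\label{spectrum}
Fix $\gamma>0$. There is a constant $c>0$ such that, if $N^\gamma\leq A\leq z$ and $B=N/A$, then for all $\xi\in\R$
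\[
\E_{A<a\leq2A}|\widehat{\nu_{a,j}}(\xi)|^2\ll(1+\sigma B\Vert\xi\Vert)^{-2}+N^{-c}.
\]
\end{Proposition}

\begin{proof}
Put $I'=[d]\setminus\{1,j\}$. By non-degeneracy there is a linear form $\ell$ on $\R^{I'}$, depending only on $L$, such that $w_1=\ell((w_l)_{l\in I'})$ for all $w\in V$. It follows that
\begin{equation}\label{lower}
\Vert(\zeta_1,k)\Vert_I\geq\Vert k\Vert_{I'},\qquad\Vert(\zeta_1,k)\Vert_I\gg N|\zeta_1-\ell(k)|.
\end{equation}
Suppose that $k\in\Z^{I'}$ and $0<\Vert k\Vert_{I'}\leq N^{\eta/2}$, and let $w$ attain the minimum in the definition of this norm. Definition \ref{irr} gives $\Vert w_1\Vert>N^{\eta-\theta}$, while $\ell(k)=w_1+O(N^{\eta/2-1})$. Therefore
\begin{equation}\label{sep}
\Vert\ell(k)\Vert>\tfrac12N^{\eta-\theta}.
\end{equation}

By Poisson summation, $\widehat{\nu_{a,j}}(\xi)=\Sigma(\xi)/\Sigma(0)$, where
\[
\Sigma(\xi)=\sum_{k_1\in\Z}\ \sum_{k\in\Z^{I'}}\widehat\Phi\Big(\frac{k_1+\xi}{a},k\Big).
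\]
The function $\Phi$ is a product of positive definite functions, so $\widehat\Phi\geq0$. It is supported on a symmetric convex body and is $\gg1$ on a fixed dilate of that body. Hence $\Sigma(0)\geq\widehat\Phi(0)\gg W$, in the notation of Lemma \ref{decay}.

By that lemma and \eqref{lower}, and since $\sigma B\geq1$, the terms with $k=0$ contribute $O(W(1+\sigma B\Vert\xi\Vert)^{-2})$ to $\Sigma(\xi)$. The frequencies $\zeta$ with $\Vert\zeta\Vert_I>N^{\eta/4}$ contribute $O(W/N)$. By \eqref{lower} there are no other terms, unless some $k\in\Z^{I'}$ satisfies
\[
0<\Vert k\Vert_{I'}\leq N^{\eta/4},\qquad\Vert a\ell(k)-\xi\Vert\leq\delta:=C'N^{\eta/2-\theta},
\]
where $C'$ depends only on $L$. Call $a$ exceptional if this happens.

Apply Lemma \ref{dilates} with the norm $N^{-\eta/4}\Vert\cdot\Vert_{I'}$, with $C=d+1$, and with $\eta/4$ in place of its parameter $\gamma$. Its hypothesis follows from \eqref{sep}. Covering $(A,2A]$ by short intervals, we see that the proportion of exceptional $a$ is $O(N^{-c})$ for some $c>0$. For these $a$ we use $|\widehat{\nu_{a,j}}|\leq1$.
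\end{proof}

\section{A Generalised von Neumann Theorem for convolutions}\label{secGvN}

\begin{Theorem}\label{gvn}
Fix $\gamma>0$. There are $t\geq2$ and $c>0$, depending only on $d$, $\eta$ and $\gamma$, such that the following holds. Let $N^\gamma\leq A\leq z$, and let $\alpha$ and $\beta$ be bounded by $1$, with $\alpha$ supported on $(A,2A]$. Then
\[
\Vert\alpha*\beta\Vert_T\ll\big(\Vert\beta\Vert_{U^t[N/A]}^c+N^{-c}\big)\log^2N.
\]
\end{Theorem}

\begin{proof}
By symmetry it suffices to bound $T(\alpha*\beta,f_2,\dots,f_d)$, where $|f_j|\leq1$. Put $B=N/A$ and $s=d-1$. We may assume that $\beta$ is supported on $[B]$. Let $N^{-\eta/8}\leq\sigma\leq1/d$. For $n\in\Z^d$ with $a\mid n_1$, put $\Psi_a(n)=\beta(n_1/a)\prod_{j\geq2}f_j(n_j)$. Then
\[
M\cdot T(\alpha*\beta,f_2,\dots,f_d)=\sum_a\alpha(a)\sum_{n\in S,\ a\mid n_1}\Psi_a(n).
\]

Let $h^{(a)}=\sum_{j=2}^dh^{(a,j)}$, with independent summands. We first replace $\Psi_a(n)$ by $\E\Psi_a(n+h^{(a)})$. Let $\partial$ be the set of $n\in S^+$ for which some $n_i$ is within $d\sigma N$ of $1$ or $N$, or some coordinate of $Ln+v$ is within $d\sigma\eps$ of $\pm\eps$. By \eqref{shifts}, $\partial$ contains the symmetric difference of $S$ and $S+h^{(a)}$. By Lemma \ref{count}, $|\partial|\ll\sigma M$. So, by Cauchy--Schwarz and \eqref{fibre}, the replacement costs at most
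\[
\sum_{n\in\partial,\ n_1\geq1}\tau(n_1)\ll(\sigma M)^{1/2}\Big(\frac MN\sum_{n_1\leq2N}\tau(n_1)^2\Big)^{1/2}\ll\sigma^{1/2}M\log^2N.
\]

For fixed $n$ and $a$, the factor $f_j(n_j+h_j^{(a)})$ does not depend on $h^{(a,j)}$. Hence \eqref{boxcs} gives $|\E\Psi_a(n+h^{(a)})|^{2^s}\leq\Xi_a(n_1/a)$, where
\[
\Xi_a(b)=\E\prod_{\omega\in\{0,1\}^{\{2,\dots,d\}}}\beta(b+b_2^{\omega_2}+\dots+b_d^{\omega_d})\geq0
\]
and the $b_j^0,b_j^1$ are independent with distribution $\nu_{a,j}$.

Regard $\beta$ and the $\nu_{a,j}$ as living on $G=\Z/\lceil5B\rceil\Z$. For $b\in[B]$ all the arguments above lie in $[-B,2B]$, so $\Xi_a(b)$ is unchanged. The average of $\Xi_a$ over $G$ is $\Vert\beta\Vert_{\nu_{a,2},\dots,\nu_{a,d}}^{2^s}$. By \eqref{fibre}, H\"older's inequality and the positivity of $\Xi_a$,
\[
\sum_{n\in S,\ a\mid n_1}|\E\Psi_a(n+h^{(a)})|\ll\frac MN\sum_{b\in[B]}\Xi_a(b)^{1/2^s}\ll\frac MA\Vert\beta\Vert_{\nu_{a,2},\dots,\nu_{a,d}}.
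\]

If $q$ is a sufficiently large fixed power of $2$, then Proposition \ref{spectrum} gives
\[
\sum_{\xi\in\widehat G}\big(\E_a|\widehat{\nu_{a,j}}(\xi)|^2\big)^q\ll\sigma^{-1}\qquad(2\leq j\leq d).
\]
We may therefore apply Proposition \ref{concat}. Since $\Vert\beta\Vert_{U^t(G)}\ll\Vert\beta\Vert_{U^t[B]}$, we obtain
\[
|T(\alpha*\beta,f_2,\dots,f_d)|\ll\sigma^{1/2}\log^2N+\sigma^{-C_1}\Vert\beta\Vert_{U^t[B]}^{c_1}
\]
for some $t$, $C_1$ and $c_1>0$. Take $\sigma$ to be the larger of $N^{-\eta/8}$ and a small constant multiple of $\Vert\beta\Vert_{U^t[B]}^{c_1/(2C_1)}$.
\end{proof}

We write $f\sim_tg$ if $\sup_{1\leq X\leq N}\Vert f-g\Vert_{U^t[X]}$ is negligible. The bound in Theorem \ref{gvn} is polynomial, so it extends to tame functions by truncation.

\begin{Corollary}\label{tame}
Fix $\gamma>0$ and let $t=t(\gamma)$ be as in Theorem \ref{gvn}. If $\alpha$ and $\beta$ are tame, $\alpha$ is supported on $(N^\gamma,z]$, and $\beta\sim_t0$, then $\alpha*\beta\approx0$.
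\end{Corollary}

\begin{proof}
Let $Z=\log^DN$, and put $\alpha'=\alpha1_{|\alpha|\leq Z}$ and $\beta'=\beta1_{|\beta|\leq Z}$. The exponents written as $O(1)$ below do not depend on $D$. We have
\[
|\alpha*\beta-\alpha'*\beta'|\leq Z^{-1}(\alpha^2*|\beta|+|\alpha|*\beta^2),
\]
so $\Vert\alpha*\beta-\alpha'*\beta'\Vert_T\ll Z^{-1}\log^{O(1)}N$ by \eqref{crude}.

Let $k=\lceil3/c\rceil$. Since $|\beta-\beta'|\leq Z^{-k}|\beta|^{k+1}$, inequality \eqref{holder} gives $\Vert\beta'\Vert_{U^t[X]}\ll Z^{-k}\log^{O(1)}N$ for all $X\leq N$. Apply Theorem \ref{gvn} to $\beta'/Z$ and the dyadic pieces of $\alpha'/Z$. This gives $\Vert\alpha'*\beta'\Vert_T\ll Z^{-1}\log^{O(1)}N$. As $D$ is arbitrary, the result follows.
\end{proof}

\section{Reduction to divisor sums}\label{secDiv}

Every arithmetic function can be written uniquely as $\phi=\sum_{y\in[N]}c(y)1_{[y]}$. We put $\Var\phi=\sum_y|c(y)|$, and say that $\phi$ has \emph{small variation} if $\Var\phi\ll\log^{O(1)}N$. We have $\Var(\phi\psi)\leq\Var\phi\cdot\Var\psi$. For a natural number $r$, both $\phi(r\,\cdot)$ and $\phi(\lceil\cdot/r\rceil)$ have variation at most $\Var\phi$.

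\begin{Definition}[Regularity]
A \emph{divisor sum of level $R$} is a function $\sum_{r\leq R}\delta_r*\phi_r$ with $\Var\phi_r\ll(\tau(r)\log N)^{O(1)}$. Let $f$ be tame.
\begin{enumerate}[(1)]
\item We call $f$ \emph{Gowers-regular} if, for all fixed $t\geq2$ and $\gamma>0$, there is a divisor sum $f^\sharp$ of level $N^\gamma$ with $f\sim_tf^\sharp$.
\item We call $f$ \emph{$T$-regular} if there is a divisor sum $f^\sharp$ of level $R_0$ with $f\approx f^\sharp$.
\end{enumerate}
\end{Definition}

\begin{Lemma}[Convolution preserves uniformity]\label{conv}
Fix $t\geq2$. Let $\alpha$ be tame, and suppose that the functions $\beta_a$ are tame and satisfy $\beta_a\sim_t0$, uniformly in $a$. Then $\sum_a\alpha(a)\,\delta_a*\beta_a\sim_t0$.
\end{Lemma}

\begin{proof}
Let $f$ be the restriction of this sum to $[X]$. It is tame. In the definition of the Gowers norm, expand $f$ at the vertex $\omega=0$ and split the differences into residue classes modulo $a$. This gives
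\[
X^{t+1}\Vert f\Vert_{U^t[X]}^{2^t}=\sum_{a\leq X}\alpha(a)\sum_{r\in[a]^t}\ \sum_{b\in[X/a]}\sum_{h\in\Z^t}\beta_a(b)\prod_{\omega\neq0}f\big(a(b+\omega\cdot h)+\omega\cdot r\big).
\]
By the Gowers--Cauchy--Schwarz inequality and \eqref{holder}, the sum over $b$ and $h$ is
\[
\ll(X/a)^{t+1}\Vert\beta_a\Vert_{U^t[X/a]}\prod_{\omega\neq0}\Big(\frac aX\sum_{b\in\Z}|f(ab+\omega\cdot r)|^{2^t}\Big)^{1/2^t}.
\]
Each $\omega\cdot r$ is uniformly distributed modulo $a$. So, by H\"older's inequality, the average of the product over $r$ is $\log^{O(1)}N$. Hence
\[
\Vert f\Vert_{U^t[X]}^{2^t}\ll\log^{O(1)}N\sum_{a\leq X}\frac{|\alpha(a)|}{a}\Vert\beta_a\Vert_{U^t[X/a]},
\]
which is negligible.
\end{proof}

\begin{Lemma}[Inserting a prime]\label{insert}
Fix $t\geq2$ and $0<\gamma<1$, and put $Y=N^\gamma$ and $P=Y^{2^{-t-2}}$. Let $\varpi$ be the multiple of the indicator function of the primes in $(P,2P]$ for which $\sum_p\varpi(p)/p=1$. If the functions $\psi_p$ vanish on $[Y]$ and $\Var\psi_p\ll1$, then, as functions of $n$,
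\[
\sum_p\varpi(p)1_{p\mid n}\psi_p(n)\ \sim_t\ \sum_p\frac{\varpi(p)}{p}\psi_p(n).
\]
In particular, if $\phi$ vanishes on $[Y]$ and $\Var\phi\ll1$, then
\begin{equation}\label{ins}
\phi\sim_t\sum_p\varpi(p)\,\delta_p*\phi(p\,\cdot).
\end{equation}
\end{Lemma}

\begin{proof}
Note that $\varpi\ll\log N$. We must bound the $U^t[X]$ norm of the difference, and may assume that $X>Y$. Expand its $2^t$-th power as a sum over tuples of primes $(p_\omega)$, and write each $\psi_p$ as a combination of functions $1_{[y]}$. We are left with sums of
\[
\prod_{\omega\in\{0,1\}^t}\Big(1_{p_\omega\mid n+\omega\cdot h}-\frac1{p_\omega}\Big)
\]
over the integer points $(n,h)$ of convex subsets of $[-X,X]^{t+1}$. This product has a period $Q\leq(2P)^{2^t}$ in every variable. If $\mathfrak m$ is its mean, each sum is therefore $O(X^{t+1}(|\mathfrak m|+Q/X))$.

The mean factorises over the distinct primes in the tuple, and vanishes if some prime occurs only once. Otherwise each distinct prime $p$ contributes $O(p^{-2})$, since any two of the forms $n+\omega\cdot h$ are independent modulo $p$. The sum of $|\mathfrak m|$ over all tuples is thus $O(1/P)$. So is the sum of $Q/X$, by the choice of $P$.
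\end{proof}

\begin{Lemma}[Gowers-regular functions]\label{ring}
The class of Gowers-regular functions is closed under addition, under convolution, and under multiplication by functions of small variation. It contains $1$, $\mu$ and $\Lambda$. For fixed $\gamma>0$ it also contains the indicator function of the primes in any subinterval of $(N^\gamma,N]$.
\end{Lemma}

\begin{proof}
Closure under addition is clear. Multiplication by a function of small variation preserves divisor sums. It preserves $\sim_t$ because $\Vert f1_{[y]}\Vert_{U^t[X]}\leq\Vert f\Vert_{U^t[\min(X,y)]}$.

For convolutions, take $t$, $Y$, $P$ and $\varpi$ as in Lemma \ref{insert}. By Lemma \ref{conv} we may replace both factors by divisor sums of level $Y$. By the same lemma it then suffices to prove the following claim: if $\Var\phi,\Var\psi\ll1$, then $\phi*\psi\sim_tf^\sharp$ for some divisor sum $f^\sharp$ of level $Y$. This gives level $Y^3$ for the original convolution, which is enough because $Y$ is an arbitrarily small power of $N$.

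We prove the claim for $\phi$ supported on $[P^k]$, by induction on $k$. A bounded value of $k$ covers all cases. If $\phi$ or $\psi$ is supported on $[Y]$, then $\phi*\psi$ is already a divisor sum of level $Y$. This settles $k=1$, and allows us to assume that both functions vanish on $[Y]$. By \eqref{ins} and Lemma \ref{conv},
\[
\phi*\psi\sim_t\sum_p\varpi(p)\,\phi(p\,\cdot)*\delta_p*\psi=\sum_a\delta_a*\beta_a,
\]
where $\beta_a(n)=\sum_p\varpi(p)1_{p\mid n}\phi(pa)\psi(\lceil n/p\rceil)$. Apply Lemma \ref{insert} to each $\beta_a$, and then Lemma \ref{conv}. We get
\[
\phi*\psi\sim_t\sum_p\frac{\varpi(p)}{p}\,\phi(p\,\cdot)*\psi(\lceil\cdot/p\rceil).
\]
This is a convex combination of convolutions whose first factor is supported on $[P^{k-1}]$. The induction is complete.

The functions $1$ and $\log$ have small variation, so they are divisor sums of level $1$. By Theorem \ref{leng} we have $\mu\sim_t\mu_{\leq Y}$, and $\mu_{\leq Y}$ is a divisor sum of level $Y$. Hence $\mu$ and $\Lambda=\mu*\log$ are Gowers-regular. For the last assertion, multiply $\Lambda$ by the restriction of $1/\log$ to the interval. The higher prime powers may be removed by \eqref{holder}.
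\end{proof}

\begin{Proposition}[Convolutions are $T$-regular]\label{regular}
Fix $\gamma>0$. If $\alpha$ and $\beta$ are Gowers-regular and $\alpha$ is supported on $(N^\gamma,z]$, then $\alpha*\beta$ is $T$-regular.
\end{Proposition}

\begin{proof}
Let $t=t(\gamma)$ and $Y=N^{\eta/(10d)}$, and take $P$ and $\varpi$ as in Lemma \ref{insert}. By Corollary \ref{tame} we may replace $\beta$ by a divisor sum $\sum_{r\leq Y}\delta_r*\phi_r$. The restrictions of the $\phi_r$ to $[Y]$ contribute to $\alpha*\beta$ a tame function supported on $[zY^2]$. Since $zY^2\leq N^{3/5}$, this may be discarded by \eqref{crude}. So we assume that each $\phi_r$ vanishes on $[Y]$.

By \eqref{ins}, Lemma \ref{conv} and Corollary \ref{tame},
\[
\alpha*\beta\approx\sum_p\varpi(p)\,\delta_p*\beta_p,\qquad\beta_p:=\alpha*\sum_{r\leq Y}\delta_r*\phi_r(p\,\cdot).
\]
We now use $p$ as the short variable. Let $t'=t(\log P/\log N)$. By Lemma \ref{ring} there are divisor sums $\beta_p^\sharp$ of level $Y$ with $\beta_p\sim_{t'}\beta_p^\sharp$, uniformly in $p$. By Corollary \ref{tame} there is a negligible quantity $\Delta\geq N^{-1/3}$ such that
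\[
\Vert(\varpi1_J)*(\beta_p-\beta_p^\sharp)\Vert_T\leq\Delta^2
\]
for every prime $p\in(P,2P]$ and every interval $J$.

Split $(P,2P]$ into $O(1/\Delta)$ intervals of length at most $\Delta P$, and let $p^*$ be the least prime in the interval containing $p$. Summing over these intervals gives
\[
\sum_p\varpi(p)\,\delta_p*\beta_{p^*}\approx\sum_p\varpi(p)\,\delta_p*\beta_{p^*}^\sharp.
\]
The right-hand side is a divisor sum of level $2PY\leq R_0$.

It remains to compare $\beta_p$ with $\beta_{p^*}$. For $X\geq N^{1/3}$ we have
\[
\sum_{b\leq X}|\phi_r(pb)-\phi_r(p^*b)|\ll\Delta X\Var\phi_r,
\]
as one sees by considering $\phi_r=1_{[y]}$. Apply this with $X=N/(par)$ and sum over $p$, $a$ and $r$. It follows that $\sum_p\varpi(p)\,\delta_p*(\beta_p-\beta_{p^*})$ has $\ell^1$ norm $O(\Delta N\log^{O(1)}N)$. By \eqref{crude} it may be discarded.
\end{proof}

\section{Proof of the main theorem}\label{secProof}

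We say that a tame function $f$ has \emph{density} $\bar f$ if $\bar f$ has small variation and
\[
\max_{y\leq N}\frac1N\Big|\sum_{n\leq y}(f(n)-\bar f(n))\Big|
\]
is negligible. A density is itself $T$-regular.

\begin{Lemma}[Passing to densities]\label{density}
Suppose that the tame function $f_i$ has density $\bar f_i$, and that $f_j$ is $T$-regular for all $j\neq i$. Then replacing $f_i$ by $\bar f_i$ changes $T(f_1,\dots,f_d)$ by a negligible amount.
\end{Lemma}

\begin{proof}
First observe that if $g_1,\dots,g_d$ are tame and one of them is $\approx0$, then $T(g_1,\dots,g_d)$ is negligible. Indeed, by \eqref{crude}, truncating the others at height $Z=\log^DN$ costs $O(Z^{-1}\log^{O(1)}N)$, with exponent independent of $D$. What remains is negligible.

Take $i=1$. By this observation we may assume that $f_2,\dots,f_d$ are divisor sums of level $R_0$. Write
\[
f_j(n)=\sum_{r\leq R_0}\sum_yc_j(r,y)1_{r\mid n}1_{n\leq ry},\qquad\sum_{r,y}\frac{|c_j(r,y)|}{r}\ll\log^{O(1)}N.
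\]
Put $g=f_1-\bar f_1$, and consider one term from each of these sums. By Lemma \ref{count}, its contribution to $T(g,f_2,\dots,f_d)$ is $\prod_jc_j(r_j,y_j)/r_j$ times
\[
\frac1M\sum_{n_1}g(n_1)\big(V_Q(n_1)+O(N^{-\eta/8}M/N)\big)
\]
for some box $Q$. This is negligible, by \eqref{section} and partial summation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Let $Y=R_0^{1/2}$ and $g=\mu_{>Y}*1$. Vaughan's identity reads
\[
\Lambda=\Lambda_{\leq Y}+\mu_{\leq Y}*\log-\mu_{\leq Y}*\Lambda_{\leq Y}*1+g*\Lambda_{>Y}.
\]
The first three terms are divisor sums of level $R_0$. On $[N]$ the last term equals
\[
g_{\leq\sqrt N}*\Lambda_{>Y}+(\Lambda1_{(Y,\sqrt N]})*g_{>\sqrt N}.
\]
All four factors are Gowers-regular, by Lemma \ref{ring}. In each product the first factor is supported on $(Y,\sqrt N]$, and $\sqrt N\leq z$ because $\theta=1/2$. So $\Lambda$ is $T$-regular, by Proposition \ref{regular}. By the prime number theorem it has density $1$. Apply Lemma \ref{density} to each argument in turn, and then use \eqref{ones}.
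\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Fix a large number $s$, and put $z_0=R_0^{1/s}$ and $z_1=N^{1-\theta}$. Let $\rho_i$ be the indicator function of the integers with no prime factor at most $z_i$. Let $P_1$ and $P_2$ be the indicator functions of the primes in $(z_0,z_1]$ and in $(z_1,N]$.

We first construct a $T$-regular majorant for $\rho_1$. On squarefree integers,
\[
\rho_0-\rho_1=P_1*\sum_{i\geq1,\ j\geq0}\frac{P_1^{*(i-1)}*P_2^{*j}}{i!\,j!},
\]
and the sum has boundedly many non-zero terms. Both sides are bounded and supported on the support of $\rho_0$, which contains $O(N/z_0)$ integers that are not squarefree. So $\rho_0-\rho_1$ is $T$-regular, by Lemma \ref{ring}, Proposition \ref{regular} and \eqref{crude}.

The fundamental lemma of the sieve \cite[Lemma 6.3]{IK} provides weights $\lambda^\pm$, bounded by $1$ and supported on $[R_0]$, such that
\[
\lambda^-*1\leq\rho_0\leq\lambda^+*1,\qquad\sum_r\frac{\lambda^\pm(r)}r=(1+O(e^{-s}))\prod_{p\leq z_0}\Big(1-\frac1p\Big).
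\]
Thus $w:=(\lambda^+-\lambda^-)*1$ has a constant density $\bar w$, with $0\leq\bar w\ll se^{-s}/\log N$. The function $f:=\lambda^+*1-(\rho_0-\rho_1)$ is $T$-regular, and
\[
P_2\leq\rho_1\leq f\leq\rho_1+w.
\]

Since $\theta<2/3$ we have $z_1^3>N$. So, apart from $O(\sqrt N)$ values, $E:=\rho_1-P_2$ is the indicator function of the products of two distinct primes exceeding $z_1$. By the prime number theorem, $P_2$ and $E$ have densities
\[
\bar P_2(n)=\frac{1_{n\geq2}}{\log n},\qquad\bar E(n)=\sum_{z_1<p<\sqrt n}\frac1{p\log(n/p)}.
\]
Put $\bar\rho_1=\bar P_2+\bar E$. These densities are bounded. For $n\geq N\log^{-d-1}N$, Mertens' theorem gives
\[
\bar E(n)\log N=\int_{1-\theta}^{1/2}\frac{du}{u(1-u)}+o(1)=\kappa+o(1),\qquad\bar\rho_1(n)\log N=1+\kappa+o(1).
\]

Since $0\leq P_2\leq f$, we have
\[
\prod_jP_2(n_j)\geq\prod_jf(n_j)-\sum_i(f-P_2)(n_i)\prod_{j\neq i}f(n_j).
\]
Sum this over $S$. In the first term, bound one factor $f$ below by $\rho_1$, and then replace $\rho_1$ by $\bar\rho_1$ using Lemma \ref{density}. Do this for each factor in turn. In the $i$-th subtracted term, first bound $f-P_2$ above by $E+w$ and replace this by $\bar E+\bar w$. Then bound each factor $f$ in turn by $\rho_1+w$, and replace this by $\bar\rho_1+\bar w$. At every step the other $d-1$ arguments are non-negative and $T$-regular, so these operations are valid.

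By \eqref{fibre}, the points with a coordinate less than $N\log^{-d-1}N$ may now be ignored. Using \eqref{ones}, we conclude that
\[
T(P_2,\dots,P_2)\log^dN\geq\big((1+\kappa)^d-d\kappa(1+\kappa)^{d-1}\big)\frac{\Vol}{M}-O(se^{-s})-o(1).
\]
The constant in $O(se^{-s})$ is independent of $s$, and $s$ may be taken arbitrarily large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(3)]
Fix a small $\gamma>0$. Let $\alpha$ be the indicator function of the primes in $(N^\gamma,N^{\eta/4}]$, and put
\[
\mathcal L=\sum_p\frac{\alpha(p)}p=\log\frac{\eta}{4\gamma}+o(1).
\]
The Tur\'an--Kubilius inequality gives $\sum_{n\leq N}|\mathcal L^{-1}(\alpha*1)(n)-1|\ll N\mathcal L^{-1/2}$, with an absolute constant. Also $\mu(n)(\alpha*1)(n)=-(\alpha*\mu)(n)$, unless $p^2\mid n$ for some $p>N^\gamma$. By \eqref{crude},
\[
\Vert\mu\Vert_T\leq\mathcal L^{-1}\Vert\alpha*\mu\Vert_T+O(\mathcal L^{-1/2})+o(1).
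\]
The first term is negligible, by Theorems \ref{gvn} and \ref{leng} and a dyadic decomposition. Let $N\to\infty$ and then $\gamma\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(4)]
Let $\alpha$ and $\beta$ be the indicator functions of the primes in $(N^{\eta/8},N^{\eta/4}]$ and in $(N^{\eta/4},N]$. Then $f=\alpha*\beta$ is the indicator function of a set of products of two primes, and it is $T$-regular by Proposition \ref{regular}. It has density
\[
\bar f(n)=\sum_{p<nN^{-\eta/4}}\frac{\alpha(p)}{p\log(n/p)},
\]
which is at least $1/(2\log N)$ for $n\geq\sqrt N$. Apply Lemma \ref{density} to the arguments of $T(\beta,f,\dots,f)$, beginning with the first. The result follows from \eqref{fibre} and \eqref{ones}.
\end{proof}

\appendix

\section{Gowers norms and concatenation}\label{appG}

For $t\geq2$, $X\geq1$ and a real function $f$, we put
\[
\Vert f\Vert_{U^t[X]}^{2^t}=X^{-t-1}\sum_{n\in\Z}\sum_{h\in\Z^t}\prod_{\omega\in\{0,1\}^t}(f1_{[X]})(n+\omega\cdot h).
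\]
This agrees with the usual normalisation up to constant factors. H\"older's inequality gives
\begin{equation}\label{holder}
\Vert f\Vert_{U^t[X]}^{2^t}\ll\frac1X\sum_{n\in[X]}|f(n)|^{2^t}.
\end{equation}

The next theorem is due to Leng \cite{L}, and rests on the inverse theorem of Leng, Sah and Sawhney \cite{LSS}. It is stated in this form in \cite[Proposition 4.1]{MTW}.

\begin{Theorem}[Leng]\label{leng}
For all $t\geq2$, $D>0$ and $X\geq3$ we have $\Vert\mu\Vert_{U^t[X]}\ll_{t,D}\log^{-D}X$.
\end{Theorem}

We use the standard Cauchy--Schwarz inequalities of \cite[Appendix B]{GT}. In particular, let $h_1,\dots,h_s$ be independent random variables, let $F$ be a real function of them, and let each $F_i$ be bounded by $1$ and not depend on $h_i$. Then
\begin{equation}\label{boxcs}
|\E\,FF_1\cdots F_s|^{2^s}\leq\E\prod_{\omega\in\{0,1\}^s}F(h_1^{\omega_1},\dots,h_s^{\omega_s}),
\end{equation}
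where $h_i^0,h_i^1$ are independent copies of $h_i$.

For the rest of this appendix, $G$ is a finite abelian group and $f:G\to[-1,1]$. Let $\nu=(\nu_1,\dots,\nu_s)$ be a tuple of probability measures on $G$. We write $\E_{h:\nu}$ for the expectation in which the $h_i$ are independent and each $h_i$ is the difference of two independent samples from $\nu_i$. Put $\Delta_hf(x)=\prod_\omega f(x+\omega\cdot h)$. The \emph{box norm} is defined by
\[
\Vert f\Vert_\nu^{2^s}=\E_{h:\nu}\E_{x\in G}\Delta_hf(x).
\]
It lies in $[0,1]$ and does not depend on the order of the measures. If every $\nu_i$ is the uniform measure $u$, it is $\Vert f\Vert_{U^s(G)}$. If $\nu'$ is another tuple, of length $r$, then
\begin{equation}\label{induct}
\Vert f\Vert_{\nu,\nu'}^{2^{s+r}}=\E_{h:\nu'}\Vert\Delta_hf\Vert_\nu^{2^s}.
\end{equation}
For functions $f_\omega$ bounded by $1$, the Gowers--Cauchy--Schwarz inequality gives
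\begin{equation}\label{gcs}
\Big|\E_{h:\nu}\E_x\prod_\omega f_\omega(x+\omega\cdot h)\Big|\leq\Vert f_0\Vert_\nu.
\end{equation}

The following two results are variants of results in \cite{KKL,GS}. We include proofs because we need a hypothesis phrased in terms of Fourier coefficients. The index $a$ runs over a finite set, and $\star$ denotes convolution of measures.

\begin{Lemma}\label{onestep}
Let $s\geq0$. For each $a$, let $\nu_a$ be an $s$-tuple of probability measures and let $\rho_a$ be a probability measure. Then
\[
\Big(\E_a\Vert f\Vert_{\nu_a,\rho_a}^{2^{s+1}}\Big)^2\leq\E_{a,a'}\Vert f\Vert^2_{\nu_a,\nu_{a'},\rho_a\star\rho_{a'}}.
\]
\end{Lemma}

\begin{proof}
We have $\Vert f\Vert_{\nu_a,\rho_a}^{2^{s+1}}=\E_xf(x)D_a(x)$, where
\[
D_a(x)=\E_{k:\rho_a}\E_{h:\nu_a}f(x+k)\prod_{\omega\neq0}\Delta_kf(x+\omega\cdot h).
\]
By Cauchy--Schwarz, the left-hand side of the lemma is at most $\E_{a,a'}\E_xD_a(x)D_{a'}(x)$. If $s=0$, this is the right-hand side.

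Otherwise expand $D_aD_{a'}$ and fix $k$ and $k'$. We obtain an average as in \eqref{gcs}, for the tuple $(\nu_a,\nu_{a'})$, with $f_0(x)=f(x+k)f(x+k')$. Therefore
\[
\E_xD_a(x)D_{a'}(x)\leq\E_{k:\rho_a}\E_{k':\rho_{a'}}\Vert\Delta_{k'-k}f\Vert_{\nu_a,\nu_{a'}}=\E_{k:\rho_a\star\rho_{a'}}\Vert\Delta_kf\Vert_{\nu_a,\nu_{a'}}.
\]
H\"older's inequality and \eqref{induct} finish the proof.
\end{proof}

\begin{Proposition}[Concatenation]\label{concat}
Let $s\geq1$ and let $q$ be a power of $2$. There are $t\geq2$ and $C,c>0$, depending only on $s$ and $q$, with the following property. If the probability measures $\nu_{a,j}$ satisfy
\[
\sum_{\xi\in\widehat G}\big(\E_a|\widehat{\nu_{a,j}}(\xi)|^2\big)^q\leq\Theta\qquad(1\leq j\leq s),
\]
then $\E_a\Vert f\Vert_{\nu_{a,1},\dots,\nu_{a,s}}\leq\Theta^C\Vert f\Vert_{U^t(G)}^c$.
\end{Proposition}

\begin{proof}
Note that $\Theta\geq1$. For $X,Y\in[0,1]$, write $X\preceq Y$ if $X\leq\Theta^CY^c$ for some $C,c>0$ depending only on $s$ and $q$. This relation is transitive and is unaffected by taking fixed powers of either side. By Jensen's inequality it is preserved by averaging.

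We use induction on $s$. Put $\nu_a=(\nu_{a,1},\dots,\nu_{a,s-1})$. Apply Lemma \ref{onestep} $\log_2q$ times, each time regarding the pair $(a,a')$ as a new index. This gives
\[
\E_a\Vert f\Vert_{\nu_a,\nu_{a,s}}\preceq\E_{a_1,\dots,a_q}\Vert f\Vert_{\nu,\rho},
\]
where $\nu=(\nu_{a_1},\dots,\nu_{a_q})$ and $\rho=\nu_{a_1,s}\star\dots\star\nu_{a_q,s}$.

Let $r$ be the length of $\nu$, and put $K=\sum_\xi|\widehat\rho(\xi)|^2$. Fourier coefficients are bounded by the $U^2(G)$ norm, so \eqref{induct} gives
\[
\Vert f\Vert_{\nu,\rho}^{2^{r+1}}=\E_{h:\nu}\sum_\xi|\widehat\rho(\xi)|^2|\widehat{\Delta_hf}(\xi)|^2\leq K\,\E_{h:\nu}\Vert\Delta_hf\Vert_{U^2(G)}^2\leq K\Vert f\Vert_{\nu,u,u}^{2^{r+1}}.
\]
We have $K\geq1$, and the average of $K$ over $a_1,\dots,a_q$ is at most $\Theta$. By Cauchy--Schwarz,
\[
\E_a\Vert f\Vert_{\nu_a,\nu_{a,s}}\preceq\E_{a_1,\dots,a_q}\Vert f\Vert_{\nu_{a_1},\dots,\nu_{a_q},u,u}.
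\]
If $s=1$ we are done.

Otherwise let $t'$ be given by the induction hypothesis. For any tuple $\nu'$ of bounded length that does not depend on $a$, that hypothesis and \eqref{induct} give
\[
\E_a\Vert f\Vert_{\nu_a,\nu'}\preceq\E_{h:\nu'}\E_a\Vert\Delta_hf\Vert_{\nu_a}\preceq\E_{h:\nu'}\Vert\Delta_hf\Vert_{U^{t'}(G)}\preceq\Vert f\Vert_{u,\dots,u,\nu'},
\]
with $t'$ copies of $u$. Applying this to $a_1,\dots,a_q$ in turn proves the proposition, with $t=qt'+2$.
\end{proof}

\section{The irrationality condition in the algebraic case}

We use Schmidt's Subspace Theorem \cite{S} in the following form. Let $\ell_1,\dots,\ell_u$ be linearly independent linear forms in $u\geq2$ variables with real algebraic coefficients, and let $c>0$. Then the non-zero integer solutions of $\prod_i|\ell_i(k)|<|k|^{-c}$ lie in finitely many proper rational subspaces.

\begin{Lemma}\label{subspace}
Let $d\geq m+2$ and let $L$ be a real algebraic matrix in general position. Fix $1/2\leq\theta\leq1$ and $\delta>0$, and put $\eta=\min(\delta/d,1/10)$. If $N$ is large enough, $\eps\leq1$ and $M\geq N^{2-\theta+\delta}$, then $\eps\geq N^{-d}$ and $L$ is $(\theta,\eta)$-irrational at scale $(N,\eps)$.
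\end{Lemma}

\begin{proof}
The bound on $\eps$ follows from $M\geq1$. Fix $i\neq j$, put $I=[d]\setminus\{j\}$, and choose $J\subset I\setminus\{i\}$ of size $m$. Let $V_I\subset\R^I$ be the row space of $L_I$, and let $r=d-1-m$ be its codimension. For $l\in I\setminus J$, let $\ell_l$ be the linear form vanishing on $V_I$ that equals $x_l$ minus a combination of the coordinates in $J$. These $r$ forms have algebraic coefficients, and their common kernel is $V_I$.

Every rational subspace of dimension $r$ meets $V_I$ trivially. Indeed, form a square matrix from the rows of $L_I$ and a rational basis of the subspace. By Laplace expansion its determinant is a non-trivial rational combination of the minors of $L_I$, so it is non-zero. The same conclusion follows for rational subspaces of smaller dimension.

Suppose that $w$ violates Definition \ref{irr} with these $i$ and $j$, and let $k\in\Z^I$ be a nearest integer vector to $(w_l)_{l\in I}$. Since $|w|\ll\max_{l\in J}|w_l|$, we have $k\neq0$ for large $N$. Moreover
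\[
|k|\ll N^\eta/\eps,\qquad|\ell_i(k)|\ll N^{\eta-\theta},\qquad|\ell_l(k)|\ll N^{\eta-1}\quad(l\neq i).
\]
It follows that
\begin{equation}\label{product}
|k|^m\prod_{l\in I\setminus J}|\ell_l(k)|\ll N^{(d-1)\eta+2-\theta}/M\leq N^{-\eta}\ll|k|^{-\eta/(d+1)}.
\end{equation}

Suppose that such $w$ exist for arbitrarily large $N$. A given $k\neq0$ does not lie in $V_I$, so it can arise only for bounded $N$. Hence infinitely many vectors $k$ arise. Let $W$ be a rational subspace of least dimension $u$ that contains infinitely many of them.

If $u\leq r$ then $W\cap V_I=\{0\}$. So these vectors satisfy $|k|\ll_W\max_l|\ell_l(k)|\ll1$, which is impossible.

If $u>r$ then the $\ell_l$ are linearly independent on $W$. Complete them to a basis of the dual of $W$ by adding $u-r\leq m$ coordinate forms. By \eqref{product} and the Subspace Theorem, applied to the lattice $W\cap\Z^I$, infinitely many of the $k$ lie in a proper rational subspace of $W$. This contradicts the choice of $W$.
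\end{proof}

\end{document}
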